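\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,fullpage,theorem}
\usepackage[utf8]{inputenc}

{\theorembodyfont{\slshape}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}}
{\theorembodyfont{\upshape}
\newtheorem{remark}[proposition]{Remark}}

\numberwithin{equation}{section}
\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\HH{{\mathcal H}}
\newcommand\KK{{\mathcal K}}
\newcommand\dR{{\mathrm{dR}}}
\newcommand\rd{{\mathrm{rd}}}
\newcommand\eps{\varepsilon}
\newcommand\qed{\hfill$\square$}

\title{Appell--Lauricella Functions at Rational Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Beukers and Wolfart discovered that a transcendental hypergeometric function may take an algebraic value at a non-trivial rational point. We show that, for almost all rational parameters, the Appell--Lauricella function in any given number of variables never does so: at every regular rational point, the number~$1$ and the values of the function and of its first derivatives are linearly independent over~$\bar\Q$. The same holds at all algebraic points of degree up to a power of the denominator of the parameters.
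\end{abstract}

{\footnotesize \tableofcontents}

\section{Introduction}
\label{sintr}

In 1929 Siegel~\cite{Si29} raised the problem of the arithmetic nature of the values of hypergeometric functions at algebraic points. We consider it for the \textsl{Appell--Lauricella function}
$$
F(a;b_1,\ldots,b_r;c;z_1,\ldots,z_r)=\sum_{m_1,\ldots,m_r\ge0}\frac{(a)_{m_1+\cdots+m_r}(b_1)_{m_1}\cdots(b_r)_{m_r}}{(c)_{m_1+\cdots+m_r}\,m_1!\cdots m_r!}\,z_1^{m_1}\cdots z_r^{m_r}
$$
with rational parameters. For ${r=1}$ this is the function of Gauss, for ${r=2}$ it is Appell's~$F_1$, and in general it is Lauricella's~$F_D$. A point ${z\in\C^r}$ is called \textsl{regular} if ${0,1,z_1,\ldots,z_r}$ are pairwise distinct. The function continues analytically along every path of regular points, and the germs so obtained are its \textsl{branches}. A regular algebraic point is \textsl{exceptional} if some branch takes an algebraic value there.

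For ${r=1}$ Wolfart~\cite{Wo88} related exceptional points to complex multiplication. His work was completed by Cohen and W\"ustholz~\cite{CW02} and by Edixhoven and Yafaev~\cite{EY03}: apart from degenerate cases, there can be infinitely many exceptional points only when the monodromy group is arithmetic. For some arithmetic groups these points have been described explicitly, see \cite{Ar03,Bh26}. For ${r\ge2}$ much less is known. Desrousseaux, Tretkoff and Tretkoff~\cite{DTT08} studied the Zariski density of the exceptional set by means of a conjecture of Pink; see also \cite[Chapter~5]{Tr17}. Neither finiteness nor non-density decides whether a given point is exceptional. The theory of $G$-functions \cite{An89,Bo81} does apply to given points, but they have to be very close to the origin, and one obtains linear independence over a number field rather than transcendence.

Rational exceptional points do occur. Beukers and Wolfart~\cite{BW88} found that
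$$
F\left(\frac1{12};\frac5{12};\frac12;\frac{1323}{1331}\right)=\frac34\sqrt[4]{11},
$$
and Bailey's summation formula gives examples with arbitrarily large denominators:
$$
F\left(3c;1-3c;c;\frac12\right)=2^{2-3c}\cos\pi c.
$$
In both cases the parameters satisfy a short linear relation modulo~$\Z$. Accordingly, for ${\alpha\in\Q^s}$ or ${\alpha\in(\Q/\Z)^s}$ we set
$$
H(\alpha)=\min\bigl\{\max_i|m_i| : \ m\in\Z^s,\ m\ne0,\ m_1\alpha_1+\cdots+m_s\alpha_s\equiv0\bmod\Z\bigr\}.
$$
We write $\rd(L)$ for the root discriminant of a number field~$L$. Our result reads as follows.

\begin{theorem}
\label{thmain}
For every ${r\ge1}$ there exists ${\delta>0}$ with the following property. Let ${a,b_1,\ldots,b_r,c}$ be rational numbers with least common denominator ${n\ge2}$, put ${H=H(a,b_1,\ldots,b_r,c)}$, and assume that ${H^\delta\ge2\log n}$. Let~$z$ be a regular algebraic point such that
\begin{equation}
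\label{edeg}
\min\bigl\{[\Q(z):\Q],\ \log\rd(\Q(z))\bigr\}\le H^\delta,
\end{equation}
and let ${F_1,\ldots,F_k}$ be $\C$-linearly independent branches of~$F$ at~$z$. Then the numbers
$$
1,\qquad F_j(z),\qquad \frac{\partial F_j}{\partial z_i}(z)\qquad(1\le i\le r,\ 1\le j\le k)
$$
are linearly independent over~$\bar\Q$. In particular, $z$ is not exceptional.
\end{theorem}

Nothing is assumed about the height of~$z$ or about its position in~$\C^r$. For instance, if~$Q$ is large and ${q_0,\ldots,q_3}$ are distinct primes between~$Q$ and~$2Q$, then Appell's function ${F(1/q_0;1/q_1,1/q_2;1/q_3;z_1,z_2)}$ is transcendental at all regular rational points.

The hypothesis on the parameters is almost always satisfied. Put ${s=r+2}$. A non-trivial congruence with coefficients bounded by~$Q$ has at most $Qn^{s-1}$ solutions in ${(n^{-1}\Z/\Z)^s}$, and there are fewer than ${(2Q+1)^s}$ such congruences. Taking ${Q=n^{1/(2s+2)}}$ we obtain the following.

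\begin{corollary}
There exists ${\delta'=\delta'(r)>0}$ such that, for all parameters in ${(n^{-1}\Z/\Z)^{r+2}}$ apart from a proportion $O_r(n^{-1/2})$, the conclusion of Theorem~\ref{thmain} holds at every regular algebraic point of degree at most~$n^{\delta'}$.
\end{corollary}

\begin{remark}
This answers Siegel's question for almost all parameters at all rational points, and at all points of any given degree. It does not answer it at all algebraic points: we expect that condition~\eqref{edeg} is superfluous, but we have not been able to remove it.
\end{remark}

Here is an outline of the argument. The values of~$F$ are quotients of periods of cyclic covers of the line. By a theorem of W\"ustholz it is enough to show that a certain abelian variety with an action of $\Q(\zeta_n)$ has no further endomorphisms commuting with this action. This is our ``Main Lemma''. Infinitely many fibres of a family may have extra endomorphisms in general, although Masser~\cite{Ma96} showed that such fibres are sparse; here we must exclude all of them at once.

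Many eigenspaces of~$\zeta_n$ in the de Rham cohomology contain just one holomorphic form up to scalars, and this form is an eigenvector of our endomorphism. Using Frobenius at a small prime~$p$ we carry several such forms into a single eigenspace. If they are in general position there, the endomorphism is a scalar. So we have to show that certain determinants do not vanish. The entries are governed by a few $p$-adic digits of the exponents of the forms, and we can prescribe these digits by choosing the eigenspace. We prescribe them in such a way that one term of each determinant dominates the others.

The constant~$\delta$ is effective, but we have made no attempt to compute it.

Several ingredients are well known. The $p$-adic continuity of Frobenius in the exponents is Dwork's ``Boyarsky principle''~\cite{Dw83}; we prove the simple case that we need. The Cartier operator of a cyclic cover has been expressed through digits by many authors, see for instance~\cite{Bou01}. Prescribing digits by equidistribution is an idea of Ferrero and Washington~\cite{FW79}.

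\paragraph{Plan of the article}
Section~\ref{scov} contains the basic facts on cyclic covers and the statement of W\"ustholz's theorem. In Section~\ref{sml} we formulate the Main Lemma and derive Theorem~\ref{thmain} from it.

Sections~\ref{sdig} and~\ref{sres} are devoted to two elementary lemmas. In Section~\ref{sclu} we split the cohomology according to the $p$-adic position of the branch points, and in Section~\ref{sdw} we estimate Frobenius on each piece. The Main Lemma is proved in Section~\ref{sproof}.

\section{Cyclic Covers and the Theorem of W\"ustholz}
\label{scov}

We denote by $\langle\cdot\rangle$ the fractional part, and by~$\zeta$ a primitive $n$th root of unity. Let ${x_1,\ldots,x_s}$ be distinct elements of a field of characteristic~$0$ containing~$\zeta$, where ${s\ge2}$. Let ${\beta\in(n^{-1}\Z/\Z)^s}$ be such that ${\beta_1,\ldots,\beta_s}$ and their sum are non-zero. Consider the smooth projective model~$X$, possibly disconnected, of the curve
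\begin{equation}
\label{ecurve}
y^n=\prod_{i=1}^s(x-x_i)^{n\langle\beta_i\rangle},
\end{equation}
with the automorphism ${y\mapsto\zeta y}$. Its \textsl{primitive part}~$A$ is the largest quotient of the Jacobian on which this automorphism is annihilated by the $n$th cyclotomic polynomial. Thus $\Z[\zeta]$ acts on~$A$.

An element~$u$ of ${(\Z/n\Z)^\times}$ will be called an \textsl{index}. We set
$$
\beta_i(u)=\langle u\beta_i\rangle,\qquad |\beta(u)|=\beta_1(u)+\cdots+\beta_s(u),\qquad y_u=\prod_i(x-x_i)^{\beta_i(u)};
$$
the last expression stands for~$y^u$ multiplied by the appropriate integral powers of the ${x-x_i}$. It is classical (see, for instance,~\cite{DM86}) that
$$
H^1_\dR(A)=\bigoplus_u\HH_u,\qquad \dim\HH_u=s-1,
$$
where~$\HH_u$ is the space of forms ${y_uf(x)\,dx}$ modulo exact forms, $f$~being a rational function with poles only at ${x_1,\ldots,x_s,\infty}$. In particular, $H_1(A,\Q)$ has dimension ${s-1}$ over $\Q(\zeta)$.

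\begin{lemma}
\label{lbasis}
Let ${Y=\prod_i(x-x_i)^{\nu_i}}$, where ${\nu_i\equiv u\beta_i\bmod\Z}$. Then every class in~$\HH_u$ has a unique representative
$$
Y\sum_i\frac{c_i\,dx}{x-x_i}\qquad\text{with}\qquad \sum_ic_i=0.
$$
\end{lemma}

\paragraph{Proof}
Put ${\nu=\sum_i\nu_i}$. Subtracting a multiple of ${d\bigl(Y(x-x_i)^{-j}\bigr)}$ removes a term ${Y(x-x_i)^{-j-1}dx}$ with ${j\ge1}$, at the cost of a division by ${\nu_i-j}$. Subtracting a multiple of ${d(Yx^{j+1})}$ removes a term ${Yx^jdx}$ with ${j\ge0}$, at the cost of a division by ${\nu+j+1}$. Finally, a multiple of~$dY$ makes ${\sum_ic_i}$ vanish, at the cost of a division by~$\nu$. Uniqueness follows by counting dimensions. \qed

\bigskip

The holomorphic forms in~$\HH_u$ are the forms $P(x)\,\omega_u$, where
$$
\omega_u=\frac{y_u\,dx}{(x-x_1)\cdots(x-x_s)}
$$
and~$P$ is a polynomial of degree less than ${s-1-|\beta(u)|}$. Two cases will matter:
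\begin{gather}
\label{eall}
\text{if ${|\beta(u)|<1}$, then all classes in $\HH_u$ are holomorphic;}\\
\label{eone}
\text{if ${s-2<|\beta(u)|<s-1}$, then the holomorphic classes in $\HH_u$ are the multiples of $\omega_u$.}
\end{gather}

Our only tool from transcendence theory is the following consequence of the analytic subgroup theorem~\cite{Wu89}. It is the case of abelian varieties of the Subgroup Theorem for $1$-motives in~\cite{HW22}.

\begin{theorem}[W\"ustholz]
\label{thwu}
Let~$G$ be an abelian variety over~$\bar\Q$, and let ${\gamma\in H_1(G,\Q)}$ and ${\omega\in H^1_\dR(G/\bar\Q)}$ satisfy ${\int_\gamma\omega=0}$. Then there is an abelian subvariety~$G'$ of~$G$ such that ${\gamma\in H_1(G',\Q)}$ and the restriction of~$\omega$ to~$G'$ is zero.
\end{theorem}

\section{Main Lemma and Proof of Theorem~\ref{thmain}}
\label{sml}

We will combine Theorem~\ref{thwu} with the statement below.

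\begin{lemma}[``Main Lemma'']
\label{lmain}
For every ${s\ge3}$ there exists ${C=C(s)\ge1}$ with the following property. Let ${\beta\in(\Q/\Z)^s}$ have order~$n$, and let ${x_1,\ldots,x_s}$ be distinct elements of a number field~$L$. Assume that~$L$ has a place of ramification index~$e$ above a prime~$p$ such that
\begin{equation}
\label{ep}
p\nmid n,\qquad p\ge C\bigl(e^2+(\log n)^2\bigr),\qquad H(\beta)\ge p^C.
\end{equation}
Let~$A$ be the primitive part of the curve~\eqref{ecurve} over~$\bar\Q$. Then every element of ${\mathrm{End}(A)\otimes\Q}$ commuting with~$\zeta$ belongs to $\Q(\zeta)$.
\end{lemma}

Let us admit this for the moment and prove Theorem~\ref{thmain}. Put ${s=r+2}$ and ${L=\Q(z)}$, and take
$$
(x_1,\ldots,x_s)=(0,1,z_1^{-1},\ldots,z_r^{-1}),\qquad \beta=(a,\,c-a,\,-b_1,\ldots,-b_r).
$$
Then~$\beta$ has order~$n$ and ${H(\beta)\ge H/2}$. Since ${H^\delta\ge2\log2>1}$, we can make~$H$ as large as we like by taking~$\delta$ small.

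First we find a suitable prime. Put ${P=(H/2)^{1/C}}$, and consider the primes ${p\nmid n}$ with ${P/2<p\le P}$. For small~$\delta$ the sum of their logarithms is at least ${P/3-\log n\ge P/4}$, and each of them satisfies~\eqref{ep} for every ${e\le H^\delta}$. So if ${[L:\Q]\le H^\delta}$ then any of them will do. Otherwise ${\log\rd(L)\le H^\delta<P/8}$. A prime all of whose places in~$L$ are ramified contributes at least ${\frac12\log p}$ to ${\log\rd(L)}$; hence one of our primes has a place with ${e=1}$. In both cases the Main Lemma applies.

Let~$A_0$ be the primitive part of the curve with the same~$n$, the two points $0,1$ and the exponents ${a,c-a}$. We work in the semisimple category of abelian varieties with an action of $\Q(\zeta)$, up to isogeny. In this category both~$A$ and~$A_0$ have endomorphism algebra $\Q(\zeta)$, the former by the Main Lemma, and the latter because $H_1(A_0,\Q)$ has dimension~$1$ over $\Q(\zeta)$. So they are simple. They are not isomorphic, their dimensions being different.

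The forms
$$
\eta_0=x^{a-1}(1-x)^{c-a-1}dx,\qquad \eta=\prod_{i=1}^r(1-z_ix)^{-b_i}\cdot\eta_0
$$
define de Rham classes over~$\bar\Q$ on~$A_0$ and~$A$ respectively, both of index~$1$. The form~$\eta$ and its derivatives ${\partial\eta/\partial z_i=b_ix(1-z_ix)^{-1}\eta}$ span the space of representatives of Lemma~\ref{lbasis} with exponents ${a,c-a,-b_1,\ldots,-b_r}$. Hence they form a basis of~$\HH_1$.

Let ${\gamma_0\in H_1(A_0,\Q)}$ be the class of a lift of the Pochhammer loop around~$0$ and~$1$. Then ${\int_{\gamma_0}\eta_0}$ is a non-zero algebraic multiple of ${B(a,c-a)}$, and this is non-zero because ${c\notin\Z}$. By Euler's integral formula and analytic continuation there are ${\gamma_1,\ldots,\gamma_k\in H_1(A,\Q)}$ such that
$$
F_j=\int_{\gamma_j}\eta\ \Big/\int_{\gamma_0}\eta_0
$$
in a neighbourhood of~$z$. As the branches are linearly independent, ${\gamma_1,\ldots,\gamma_k}$ are linearly independent over $\Q(\zeta)$.

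A non-trivial linear relation between the numbers in Theorem~\ref{thmain} can now be written as ${\int_\gamma\omega=0}$ on ${G=A_0\times A^k}$, where ${\gamma=(\gamma_0,\ldots,\gamma_k)}$ and~$\omega$ is a non-zero eigenvector of~$\zeta$ in ${H^1_\dR(G/\bar\Q)}$. Let~$G'$ be given by Theorem~\ref{thwu}. Since~$\omega$ also vanishes on ${\sum_i\zeta^iG'}$, we may assume that~$G'$ is stable under~$\zeta$. We have ${G'\ne G}$ because ${\omega\ne0}$. Hence there is a non-zero morphism from~$G$ to~$A_0$ or to~$A$ which annihilates~$\gamma$. In the first case ${\gamma_0=0}$, and in the second case ${\gamma_1,\ldots,\gamma_k}$ are linearly dependent over $\Q(\zeta)$. Both are impossible. \qed

\bigskip

For the rest of the article we keep the notation and the hypotheses of the Main Lemma. Implied constants depend only on~$s$, and~$C$ is assumed to be sufficiently large in terms of~$s$. We put
$$
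\kappa=2s^2+2,\qquad \theta=p^{-1/2}.
$$
By~\eqref{ep}, the numbers $e\theta$ and ${\theta\log n}$ may be assumed smaller than any given positive constant depending on~$s$. Note also that ${\sum_{i\in I}\beta_i\ne0}$ for every non-empty set~$I$, because ${H(\beta)>1}$.

\section{Digits}
\label{sdig}

The \textsl{digit} of an index~$u$ is the vector ${k(u)\in\{0,\ldots,p-1\}^s}$ defined by
\begin{equation}
\label{edigit}
p\,\beta(u)=k(u)+\beta(pu).
\end{equation}
Thus the digits of ${u,pu,p^2u,\ldots}$ form the real expansion of $\beta(u)$ in base~$p$, while the digits of ${p^{-1}u,\ldots,p^{-j}u}$ determine $\beta(u)$ modulo ${p^j\Z_p^s}$.

\begin{lemma}
\label{ldigits}
The digits $k(p^iu)$ with ${-\kappa\le i<3s}$ can be prescribed arbitrarily by a suitable choice of the index~$u$.
\end{lemma}

\paragraph{Proof}
Replacing~$u$ by $p^\kappa u$, we have to show that the points $\beta(u)$ meet a given cube of side ${p^{-\kappa-3s}}$. Let ${m\in\Z^s}$ be non-zero, with entries bounded by ${Q=H(\beta)^{1/3}}$. The order~$q$ of ${m\cdot\beta}$ in $\Q/\Z$ is at least ${H(\beta)/Q=Q^2}$, and the mean of ${e^{2\pi i\,m\cdot\beta(u)}}$ over all indices is ${\mu(q)/\varphi(q)\ll Q^{-1}}$. By the Erd\H{o}s--Tur\'an--Koksma inequality the discrepancy of our points is ${\ll Q^{-1}(\log Q)^s\ll p^{-C/4}}$. This is less than the volume of the cube. \qed

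\section{Residues}
\label{sres}

For a ring~$R$ we denote by $Z_m(R)$ the module of vectors in~$R^m$ whose coordinates sum to zero.

Let ${I_1,\ldots,I_m}$ be disjoint non-empty subsets of ${\{1,\ldots,s\}}$, where ${m\ge2}$, and let ${\alpha_1,\ldots,\alpha_m\in\bar\F_p}$ be distinct. For ${k\in\Z_{\ge0}^s}$ we denote by ${\rho(k)\in Z_m(\bar\F_p)}$ the vector of residues at ${\alpha_1,\ldots,\alpha_m}$ of the form
$$
\prod_{l=1}^m(t-\alpha_l)^{-N_l}\,dt,\qquad\text{where}\quad N_l=\sum_{i\in I_l}(1+k_i).
$$

\begin{lemma}
\label{lres}
There is a finite non-empty set ${\KK\subset\Z_{\ge0}^s}$, depending only on~$s$, with the following property. For any $I_l$ and $\alpha_l$ as above and any proper subspace~$E$ of $Z_m(\bar\F_p)$, the proportion of ${k\in\KK}$ with ${\rho(k)\in E}$ is less than ${1/(s2^s)}$.
\end{lemma}

\paragraph{Proof}
We choose positive integers ${B_1,\ldots,B_s}$ successively. Put ${T_i=1+2B_1+\cdots+2B_{i-1}}$. By Szemer\'edi's theorem~\cite{Sz75} we can take ${B_i\ge T_i}$ so large that every set containing a proportion at least ${1/(s2^s)}$ of~$B_i$ consecutive integers contains an arithmetic progression of length~$T_i$. Let~$\KK$ be defined by ${B_i\le k_i<2B_i}$. For ${k\in\KK}$ the numbers ${N_1,\ldots,N_m}$ are pairwise distinct. As~$C$ is large,
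\begin{equation}
\label{eksmall}
\sum_{i=1}^s(1+k_i)<p\qquad(k\in\KK).
\end{equation}

We may assume that the largest element~$i$ of ${I_1\cup\cdots\cup I_m}$ lies in~$I_1$. Fix all the coordinates of~$k$ except~$k_i$. Then ${N_2,\ldots,N_m}$ are fixed, their sum is less than~$T_i$, and~$N_1$ runs through~$B_i$ consecutive integers. By Leibniz's rule, the residue at~$\alpha_l$ with ${l\ge2}$ equals ${P_l(N_1)(\alpha_l-\alpha_1)^{-N_1}}$, where~$P_l$ is a polynomial of degree exactly ${N_l-1}$. The subspace~$E$ lies in a hyperplane ${\sum_{l\ge2}\lambda_lc_l=0}$. So ${\rho(k)\in E}$ implies that
\begin{equation}
\label{erec}
\sum_{l\ge2}\lambda_lP_l(N_1)(\alpha_l-\alpha_1)^{-N_1}=0.
\end{equation}

Restrict~$N_1$ to an arithmetic progression whose difference is positive and less than~$p$. Some of the exponentials may then become proportional. But the degrees of the~$P_l$ are distinct and less than~$p$, so the left-hand side of~\eqref{erec} remains a non-zero linear recurrence sequence. Its characteristic roots are non-zero and its order is less than~$T_i$, so it cannot have~$T_i$ consecutive zeros. Thus the solutions of~\eqref{erec} in our range contain no progression of length~$T_i$, and the lemma follows from the choice of~$B_i$. \qed

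\section{Clusters}
\label{sclu}

Let~$W$ be the ring of Witt vectors of~$\bar\F_p$, let~$K_0$ be its fraction field, and put ${K=K_0(p^{1/e})}$. We normalize the valuation~$v$ on~$\bar K$ by ${v(p)=1}$. The valuation of a vector or a matrix is the least valuation of its entries. We extend the Frobenius automorphism~$\sigma$ of~$K_0$ to~$\bar K$ so that it fixes~$p^{1/e}$. Since ${e<p}$, our place of~$L$ is tamely ramified, and we can fix an embedding of~$\bar\Q$ into~$\bar K$ which sends~$L$ into~$K$.

Borrowing a term from~\cite{DDMM23}, we call a \textsl{cluster} a subset~$\xi$ of ${\{1,\ldots,s\}}$ with at least two elements which has the form ${\{i: x_i\in\text{a disc}\}}$. For a cluster~$\xi$ choose ${i_0\in\xi}$, choose ${r_\xi\in K}$ of valuation ${\min_{i\in\xi}v(x_i-x_{i_0})}$, and introduce the coordinate ${t=(x-x_{i_0})/r_\xi}$. Let~$t_i$ be its value at~$x_i$. Then~$t_i$ is integral if and only if ${i\in\xi}$. The reductions of these~$t_i$ take ${m=m(\xi)\ge2}$ distinct values ${\alpha_1,\ldots,\alpha_m}$, and this splits~$\xi$ into subsets ${I_1,\ldots,I_m}$. We write $\rho^\xi(k)$ for the corresponding vector of Section~\ref{sres}. The clusters are the inner vertices of a rooted tree with~$s$ leaves, so that
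\begin{equation}
\label etree
\sum_\xi\bigl(m(\xi)-1\bigr)=s-1.
\end{equation}

Lift each~$\alpha_l$ to ${a_l\in W}$, and set
$$
\ell_i=t-t_i,\quad \ell_i^0=t-a_l\quad\text{if } i\in I_l;\qquad\qquad \ell_i=1-t/t_i,\quad \ell_i^0=1\quad\text{if } i\notin\xi.
$$
We have ${x-x_i=g_{\xi,i}\,\ell_i}$ with ${g_{\xi,i}\in K}$, and
\begin{equation}
\label{emax}
\text{$v(g_{\xi,i})=v(r_\xi)$ for ${i\in\xi}$,\qquad $v(g_{\xi,i})<v(r_\xi)$ for ${i\notin\xi}$.}
\end{equation}

Let~$X^\xi$ be the smooth projective model over~$W$ of the curve ${y^n=\prod_i(\ell_i^0)^{n\langle\beta_i\rangle}}$; it exists because ${p\nmid n}$. Put ${y_u^\xi=\prod_i(\ell_i^0)^{\beta_i(u)}}$, and let~$D_u^\xi$ be the eigenspace of index~$u$ in ${H^1_\dR(X^\xi/K_0)}$. It has dimension ${m(\xi)-1}$. As there are no residues in this eigenspace, it can also be computed in the Monsky--Washnitzer cohomology of the part of~$X^\xi$ above the affinoid
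$$
U=\{t:\ v(t-a_1)=\cdots=v(t-a_m)=0\}.
$$
Let~$\phi$ be the crystalline Frobenius. The \textsl{Verschiebung} ${V=p\phi^{-1}}$ maps~$D^\xi_{pu}$ bijectively to~$D^\xi_u$, and we extend it $\sigma^{-1}$-linearly to coefficients in~$\bar K$. Both~$V$ and $pV^{-1}$ preserve the lattice ${H^1_\dR(X^\xi/W)}$.

On a strict neighbourhood of~$U$ the functions $\ell_i/\ell_i^0$ are congruent to~$1$, and so their $n$th roots are given by the binomial series. Hence over~$\bar K$ the covers~$X$ and~$X^\xi$ are isomorphic above such a neighbourhood. Under this isomorphism
\begin{equation}
\label{eomega}
\omega_u=\varpi_u^\xi\,y_u^\xi f_u^\xi\,dt,\qquad\text{where}\qquad f_u^\xi=\prod_i\frac1{\ell_i^0}\left(\frac{\ell_i}{\ell_i^0}\right)^{\beta_i(u)-1}.
\end{equation}
Here ${\varpi_u^\xi\in\bar K^\times}$ is a constant of valuation ${\Lambda_\xi(\beta(u))}$, where~$\Lambda_\xi$ is the affine function on~$\R^s$ given by
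$$
\Lambda_\xi(\tau)=v(r_\xi)+\sum_i(\tau_i-1)\,v(g_{\xi,i}).
$$
It follows from~\eqref{emax} that
\begin{equation}
\label{enonconst}
\text{${\Lambda_\xi-\Lambda_{\xi'}}$ is not constant when ${\xi\ne\xi'}$.}
\end{equation}

The next statement is a special case of the description of the cohomology of a semistable curve by Coleman and Iovita~\cite{CI99}. We recall why it holds.

\begin{proposition}
\label{psplit}
Restriction of forms gives isomorphisms ${\HH_u\otimes\bar K\to\bigoplus_\xi D_u^\xi\otimes\bar K}$. Under these isomorphisms the endomorphisms of~$A$ commute with~$V$.
\end{proposition}

\paragraph{Proof}
The components of the stable reduction of the line marked at ${x_1,\ldots,x_s,\infty}$ correspond to the clusters. Our cover is tame, so after a finite extension of~$K$ the normalization of this model in~$X$ is semistable. Its components above the component~$\xi$ form the reduction of~$X^\xi$. The stabilizer of a node in the covering group has the same order as ${\sum_{i\in\xi}\beta_i}$ for some cluster~$\xi$, and so it is non-trivial. Therefore no faithful character occurs in the homology of the dual graph. It follows that~$A$ has good reduction~$\bar A$, and that the natural map ${X\to A}$ reduces to maps from the components to~$\bar A$ which induce an isomorphism
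\begin{equation}
\label{ecris}
H^1_{\mathrm{cris}}(\bar A/W)\otimes K_0\longrightarrow\bigoplus_u\bigoplus_\xi D_u^\xi
\end{equation}
compatible with Frobenius.

By Berthelot and Ogus~\cite{BO83}, after extension of scalars to~$\bar K$ the left-hand side is identified with ${H^1_\dR(A)\otimes\bar K}$, compatibly with the endomorphisms of~$A$. Pull-back in rigid cohomology can be computed with any overconvergent lift, so~\eqref{ecris} then becomes restriction of forms. Finally, the endomorphisms of~$\bar A$ commute with Frobenius. \qed

\section{Dwork's Operator}
\label{sdw}

In this section the cluster~$\xi$ is fixed, and we mostly drop it from the notation.

\subsection{The operator on functions}

For ${0<\vartheta<1}$ and a series ${f=\sum_{j\ge0}c_jt^j+\sum_l\sum_{j\ge1}c_{l,j}(t-a_l)^{-j}}$ with coefficients in~$K$ we put
$$
v_\vartheta(f)=\inf_{j,l}\ \bigl\{v(c_j)-j\vartheta,\ v(c_{l,j})-j\vartheta\bigr\}.
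$$
If this is finite then~$f$ is an overconvergent function on~$U$. We have ${v_\vartheta(fg)\ge v_\vartheta(f)+v_\vartheta(g)}$ and ${v_{\vartheta/p}(f)\ge v_\vartheta(f)}$.

Lift Frobenius by ${\phi(t)=t^p}$. Dwork's operator~$\psi$ is the continuous $\sigma^{-1}$-linear operator such that
$$
\psi(t^{j-1})=\begin{cases}t^{j/p-1}&\text{if } p\mid j,\\ 0&\text{if } p\nmid j\end{cases}\qquad(j\ge1),\qquad\qquad \psi\bigl(\phi(g)f\bigr)=g\,\psi(f).
$$
In other words, ${f\,dt\mapsto\psi(f)\,dt}$ is the trace along~$\phi$.

\begin{lemma}
\label{lpsi}
We have ${v_\theta(\psi f)\ge v_{\theta/p}(f)-\theta}$. Moreover, for ${1\le j\le p}$ the function ${\psi\bigl((t-a_l)^{-j}\bigr)}$ equals ${(t-a_l)^{-1}}$ if ${j=1}$, and~$0$ if ${j>1}$, up to an error with ${v_\theta>0}$.
\end{lemma}

\paragraph{Proof}
It suffices to treat each term of~$f$, and the powers of~$t$ present no difficulty. Write ${a=a_l}$ and ${(t-a)^p=\phi(t-a)+pg}$, where ${g\in W[t]}$ has degree less than~$p$. With ${q=\lceil j/p\rceil}$ the binomial series gives
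$$
\psi\bigl((t-a)^{-j}\bigr)=\sum_{i\ge0}\binom{-q}{i}p^i\,\frac{\psi\bigl((t-a)^{pq-j}g^i\bigr)}{(t-a)^{q+i}}.
$$
The numerator is a polynomial over~$W$ of degree less than ${q+i}$. So the $i$th term has ${v_\theta\ge i-(q+i)\theta}$, which is at least ${-j\theta/p-\theta}$. If ${j\le p}$ then ${q=1}$, the terms with ${i\ge1}$ have ${v_\theta>0}$, and the term with ${i=0}$ is as stated. \qed

\bigskip

Put ${G_i=\phi(\ell_i^0)/(\ell_i^0)^p}$. Directly from the definitions,
\begin{equation}
\label{enearone}
v_{\theta/p}(G_i-1)\ge1-\theta\ge\frac1{2e},\qquad v_\theta\left(\frac{\ell_i}{\ell_i^0}-1\right)\ge\frac1e-\theta\ge\frac1{2e}.
\end{equation}
The lift~$\phi$ extends to the cover by ${\phi(y_u)=y_u^p\prod_iG_i^{\beta_i(u)}}$, and~\eqref{edigit} gives ${y_{pu}=y_u^p\prod_i(\ell_i^0)^{-k_i(u)}}$. The trace along~$\phi$ induces~$V$ on cohomology, since its composition with~$\phi$ is multiplication by~$p$. Hence~$V$ sends the class of ${y_{pu}f\,dt}$ to the class of ${y_u\Psi_u(f)\,dt}$, where
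\begin{equation}
\label{ePsi}
\Psi_u(f)=\psi\Bigl(f\prod_i(\ell_i^0)^{-k_i(u)}G_i^{-\beta_i(u)}\Bigr).
\end{equation}
By Lemma~\ref{lpsi} and~\eqref{enearone},
\begin{equation}
\label{eloss}
v_\theta(\Psi_uf)\ge v_\theta(f)-(s+1)\theta.
\end{equation}

\subsection{Good indices}

Let~$k^\ast$ be the digit all of whose coordinates equal $\lfloor p/4s\rfloor$. We call an index~$u$ \textsl{good} if
$$
k(p^{-1}u)=k^\ast\qquad\text{and}\qquad k(u)\in\KK.
$$
The first condition and~\eqref{edigit} imply that
\begin{equation}
\label{eunits}
\text{${j+\sum_{i\in I}\beta_i(u)}$ is a $p$-adic unit for all ${I\ne\varnothing}$ and all integers ${|j|\le p/8s}$.}
\end{equation}
The second condition and~\eqref{eksmall} imply that ${|\beta(u)|<1}$.

For a good~$u$ we identify ${D_u\otimes K}$ with $Z_m(K)$ by means of the representatives ${y_u\sum_lc_l\,dt/(t-a_l)}$ of Lemma~\ref{lbasis}. By~\eqref{eall}, applied to~$X^\xi$, the whole eigenspace is holomorphic. The same description of the holomorphic forms is valid in characteristic~$p$. Hence
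\begin{equation}
\label{elattice}
\text{for a good index, the crystalline lattice in $D_u$ is $Z_m(W)$.}
\end{equation}
We write ${[f]_u\in Z_m(K)}$ for the class of ${y_uf\,dt}$.

\begin{lemma}
\label{lred}
If~$u$ is good then ${v([f]_u)\ge v_\theta(f)}$. If~$u'$ is also good and ${\beta(u)\equiv\beta(u')\bmod p^\kappa}$, then ${v([f]_u-[f]_{u'})\ge v_\theta(f)+\kappa}$.
\end{lemma}

\paragraph{Proof}
Apply the reduction from the proof of Lemma~\ref{lbasis} to ${f=t^j}$ or ${f=(t-a_l)^{-j}}$. The differences of the~$a_l$ are units, so the only denominators are those listed in that proof.

If ${j+1\le p/8s}$ then all of them are units by~\eqref{eunits}. The coordinates of $[f]_u$ are then quotients of polynomials over~$W$ in $\beta(u)$, with unit denominators, and both statements follow.

If ${j+1>p/8s}$ then, apart from a unit, we divide by at most ${j+1}$ consecutive terms of a progression of difference~$1$. These terms are non-zero, have denominator dividing~$n$, and do not exceed ${j+2}$ in absolute value. Therefore
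$$
v([f]_u)\ge-\frac{j+1}{p-1}-\frac{\log\bigl(n(j+2)\bigr)}{\log p}\ge-j\theta+\kappa,
$$
where we used~\eqref{ep}. The same holds for~$u'$, and again both statements follow. The general case is obtained by summing over the terms of~$f$. \qed

\bigskip

For a good index~$u$ we set
$$
w_u^\xi=[\Psi_uf_{pu}^\xi]_u\in Z_m(K).
$$
By~\eqref{eomega}, the $\xi$-component of $V\omega_{pu}$ is ${\sigma^{-1}(\varpi_{pu}^\xi)\,w_u^\xi}$.

\begin{lemma}
\label{lcartier}
The vector~$w_u^\xi$ is integral, and its reduction is ${\sigma^{-1}\rho^\xi(k(u))}$.
\end{lemma}

\paragraph{Proof}
Let the~$N_l$ be as in Section~\ref{sres}, with ${k=k(u)}$. By~\eqref{eomega},~\eqref{enearone} and~\eqref{ePsi},
$$
\Psi_uf_{pu}=\psi\Bigl((1+h)\prod_l(t-a_l)^{-N_l}\Bigr),\qquad v_{\theta/p}(h)\ge\frac1{2e}.
$$
By Lemma~\ref{lpsi} the contribution of~$h$ has ${v_\theta\ge1/2e-(s+1)\theta>0}$. Expand the product into partial fractions. As ${N_l<p}$, the second part of Lemma~\ref{lpsi} shows that only the simple poles survive, up to an error with ${v_\theta>0}$, and that~$\sigma^{-1}$ is applied to their coefficients. Now use Lemma~\ref{lred}. \qed

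\bigskip

If both~$u$ and $p^ju$ are good, let $M_{u,j}^\xi$ be the matrix of ${V^j:D_{p^ju}\to D_u}$ in a fixed basis of $Z_m(\Z)$. By~\eqref{elattice},
\begin{equation}
\label{eM}
\text{both $M_{u,j}^\xi$ and ${p^j(M_{u,j}^\xi)^{-1}}$ are integral.}
\end{equation}
The point of the next lemma is that this matrix hardly depends on the digit of $p^ju$.

\begin{lemma}
\label{lcont}
Let~$u$ and~$u'$ be good indices, let ${1\le j\le3s}$, and assume that ${k(p^iu)=k(p^iu')}$ for ${-\kappa\le i<j}$. Then ${w_u^\xi\equiv w_{u'}^\xi\bmod p^{\kappa-1}}$. If $p^ju$ and $p^ju'$ are good as well, then ${M_{u,j}^\xi\equiv M_{u',j}^\xi\bmod p^{\kappa-1}}$.
\end{lemma}

\paragraph{Proof}
By~\eqref{edigit} we have ${\beta(p^iu)\equiv\beta(p^iu')\bmod p^\kappa}$ for ${0\le i\le j}$. Since ${1/2e>1/(p-1)}$, it follows from~\eqref{enearone} that a power of~$G_i$ or of $\ell_i/\ell_i^0$ with exponent in ${p^\kappa\Z_p}$ is congruent to~$1$ modulo~$p^\kappa$, for $v_{\theta/p}$ and~$v_\theta$ respectively. Hence ${v_\theta(f_{pu}-f_{pu'})\ge\kappa-s\theta}$, and
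$$
v_\theta\bigl(\Psi_{p^iu}f-\Psi_{p^iu'}f\bigr)\ge v_\theta(f)+\kappa-(s+1)\theta\qquad(0\le i<j).
$$
The vector~$w_u$ and the columns of $M_{u,j}$ are obtained from functions with ${v_\theta\ge-s\theta}$ by applying at most~$3s$ of these operators, and then $[\,\cdot\,]_u$. By~\eqref{eloss} and Lemma~\ref{lred} the total loss of precision is at most ${5s^2\theta<1}$. \qed

\section{Proof of the Main Lemma}
\label{sproof}

For an index~$u$ we write ${u_j=p^{3j}u}$, where ${0\le j\le s-1}$. We consider the~$s$ vectors
$$
\Omega_j=V^{3j+1}\omega_{pu_j}\in\HH_u\otimes\bar K,
$$
which lie in a space of dimension ${s-1}$. Our aim is to choose~$u$ so that each $pu_j$ is as in~\eqref{eone}, and any ${s-1}$ of the~$\Omega_j$ are linearly independent.

By Lemma~\ref{ldigits} we may prescribe digits at will. We require that ${k(p^iu)=k^\ast}$ for ${-\kappa\le i<0}$, and that
\begin{equation}
\label{epattern}
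k(u_j)=k^{(j)}\in\KK,\qquad k(pu_j)=h^{(j)},\qquad k(p^2u_j)=k^\ast\qquad(0\le j\le s-1).
\end{equation}
The digits~$h^{(j)}$ will be chosen in Subsection~\ref{ssh}, and the digits~$k^{(j)}$ in Subsection~\ref{ssk}. In any case all the~$u_j$ are good. The $\xi$-component of~$\Omega_j$ is the product of a scalar of valuation ${\Lambda_\xi(\beta(pu_j))}$ and the integral vector
\begin{equation}
\label{ev}
v_j^\xi=M^\xi_{u,3j}\,\sigma^{-3j}\bigl(w^\xi_{u_j}\bigr)\in Z_{m(\xi)}(K).
\end{equation}

\subsection{Choice of the digits $h^{(j)}$}
\label{ssh}

Let~$\Delta$ be the set of ${\tau\in(0,1)^s}$ whose coordinates have sum strictly between ${s-2}$ and ${s-1}$. It is open and non-empty. In the space of tuples ${(\tau^{(0)},\ldots,\tau^{(s-1)})\in(\R^s)^s}$ consider all the equations
\begin{equation}
\label{ehyper}
\sum_{j\in J}\Bigl(\Lambda_{\xi(j)}(\tau^{(j)})-\Lambda_{\xi'(j)}(\tau^{(j)})\Bigr)=\frac ie.
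\end{equation}
Here ${J\subseteq\{0,\ldots,s-1\}}$, the maps $\xi(\cdot)$ and $\xi'(\cdot)$ from~$J$ to the set of clusters are distinct, and~$i$ is an integer with ${|i|\le2s^2e}$. By~\eqref{enonconst} each equation defines a hyperplane. There are $O(e)$ of them.

Divide the space into cubes of side $1/p$, with vertices in $p^{-1}\Z^{s^2}$. The number of cubes contained in~$\Delta^s$ is ${\gg p^{s^2}}$, and a hyperplane meets ${O(p^{s^2-1})}$ of them. Since $p/e$ is large, one of these cubes meets none of our hyperplanes. We define the digits~$h^{(j)}$ by saying that its lowest vertex is ${(h^{(0)},\ldots,h^{(s-1)})/p}$.

Whatever the other digits are, the point ${(\beta(pu_0),\ldots,\beta(pu_{s-1}))}$ now belongs to this cube. So each $pu_j$ is as in~\eqref{eone}, and our point satisfies none of the equations~\eqref{ehyper}.

\subsection{Choice of the digits $k^{(j)}$}
\label{ssk}

For ${J\subseteq\{0,\ldots,s-1\}}$ let $v_J^\xi$ be the exterior product of the~$v_j^\xi$ with ${j\in J}$; in particular, ${v_\varnothing^\xi=1}$. We claim that the digits~$k^{(j)}$ can be chosen so that
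\begin{equation}
\label{ewedge}
v\bigl(v_J^\xi\bigr)\le\sum_{j\in J}3j\qquad\text{for every cluster $\xi$ and every $J$ with ${|J|\le m(\xi)-1}$.}
\end{equation}
Note that the right-hand side is at most ${2s^2<\kappa-1}$.

We argue by induction. Assume that ${k^{(0)},\ldots,k^{(j-1)}}$ have been chosen. Call~$u$ \textsl{admissible} if it has all the digits chosen so far, the remaining $k^{(i)}$ being arbitrary elements of~$\KK$. Assume that~\eqref{ewedge} holds for all admissible~$u$ and all ${J\subseteq\{0,\ldots,j-1\}}$.

Fix a cluster~$\xi$ and a set ${J\subseteq\{0,\ldots,j-1\}}$ with ${|J|\le m(\xi)-2}$. Consider the linear map
$$
N:\ w\longmapsto v_J^\xi\wedge M^\xi_{u,3j}\,w
$$
on $Z_{m(\xi)}(K)$. The element~$v_J^\xi$ is decomposable, and its degree is less than the dimension. Hence exterior multiplication by it has a matrix of valuation $v(v_J^\xi)$. By~\eqref{eM} the valuation~$\mu$ of the matrix of~$N$ satisfies
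$$
\mu\le v(v_J^\xi)+3j<\kappa-1.
$$

By Lemma~\ref{lcont} and~\eqref{ev}, this matrix modulo $p^{\kappa-1}$ is the same for all admissible~$u$. So~$\mu$, and the reduction of $p^{-\mu}N$, do not depend on the admissible~$u$. In particular, they do not depend on~$k^{(j)}$. This reduction is a non-zero linear map on $Z_{m(\xi)}(\bar\F_p)$. Let~$E_{\xi,J}$ be the image of its kernel under $\sigma^{3j+1}$; this is a proper subspace. By Lemma~\ref{lcartier} and~\eqref{ev},
$$
v\bigl(v_J^\xi\wedge v_j^\xi\bigr)=\mu\qquad\text{provided that}\qquad\rho^\xi(k^{(j)})\notin E_{\xi,J}.
$$
There are at most ${s2^s}$ pairs $(\xi,J)$. By Lemma~\ref{lres} some ${k^{(j)}\in\KK}$ satisfies the last condition for all of them. This completes the induction.

\subsection{The determinants}

Fix an index~$u$ with all the chosen digits, and a subset~$J$ of ${\{0,\ldots,s-1\}}$ with ${s-1}$ elements. Expand the determinant of the vectors~$\Omega_j$, ${j\in J}$, by Laplace's rule, following the decomposition of Proposition~\ref{psplit}. There is one term for each map ${j\mapsto\xi(j)}$ on~$J$ which takes every cluster~$\xi$ exactly ${m(\xi)-1}$ times. If~$J_\xi$ denotes the preimage of~$\xi$, then the valuation of this term is
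$$
\sum_{j\in J}\Lambda_{\xi(j)}\bigl(\beta(pu_j)\bigr)+\sum_\xi v\bigl(v^\xi_{J_\xi}\bigr).
$$
By~\eqref{ewedge} the second sum is finite and lies between~$0$ and $2s^2$. It belongs to $e^{-1}\Z$, because the vectors~\eqref{ev} have coordinates in~$K$.

If two different terms had equal valuations, then one of the equations~\eqref{ehyper} would be satisfied, and we have excluded this. So the terms are non-zero and have pairwise distinct valuations. Hence the determinant is not zero.

\subsection{Conclusion}

Let ${\eps\in\mathrm{End}(A)\otimes\Q}$ commute with~$\zeta$. It preserves each eigenspace and it preserves the holomorphic classes. By~\eqref{eone}, every $\omega_{pu_j}$ is an eigenvector of~$\eps$. By Proposition~\ref{psplit}, so is every~$\Omega_j$.

We have shown that ${\Omega_1,\ldots,\Omega_{s-1}}$ is a basis of ${\HH_u\otimes\bar K}$, and that all the coordinates of~$\Omega_0$ in this basis are non-zero. Hence all the eigenvalues coincide, and~$\eps$ acts on~$\HH_u$ as a scalar. But ${\HH_u\otimes\C}$ is obtained from the $\Q(\zeta)$-vector space $H^1(A,\Q)$ by extension of scalars along an embedding of $\Q(\zeta)$ into~$\C$. So~$\eps$ is a scalar on this vector space too; that is, ${\eps\in\Q(\zeta)}$.

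This proves the Main Lemma, and with it Theorem~\ref{thmain}. \qed

\end{document}
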